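\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}
\title[Rationality of linear quotients]{Rationality of linear quotients by symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a generically free representation of a symplectic or orthogonal group $G$ over $\CC$. Bogomolov, B\"ohning and Graf von Bothmer bounded the level of stable rationality of $V/G$, for a large class of $V$, by a linear function of the rank. We prove that $V/G$ is rational for every $V$ if $G=\Sp_{2n}$ with $n\ge 6$, or if $G=\Or_m$ with $m\ge 10^5$. The same holds for $\SO_m$, $m\ge 10^5$, except possibly for harmonic cubics in an even number of variables, up to trivial summands. For the symplectic groups, exactly one of the representations considered by those authors remains undecided.
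\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over $\CC$ and $V$ a generically free representation of $G$. We write $V/G$ for any model of the field $\CC(V)^G$. It is \emph{stably rational of level $N$} if $V/G\times\PP^N$ is rational. The stable birational type of $V/G$ depends only on $G$, but the least level may depend on $V$. For a series of classical groups one therefore asks how the level grows with the rank. The best possible answer is that it is $0$.

Let $S=\CC^m$ be the standard representation. As in \cite{BBB}, an irreducible representation $U$ is an \emph{R-representation} if its stabilizer in general position is central, and an \emph{E-representation} otherwise. For an R-representation put $\tilde U=U$ if $U$ is generically free, and $\tilde U=U\oplus S$ if not. Let $\mathcal{C}$ be the class of all these $\tilde U$. The following levels were known.

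\medskip
\begin{center}
\begin{tabular}{|c|c|c|}\hline
Group & all $V$, see \cite{Bo} & $V\in\mathcal{C}$, \cite{BBB}\\ \hline\hline
$\Sp_{2n}$ & $2n^2+n$ & $2n$ for $n\ge4$\\ \hline
$\Or_m$, $\SO_{m}$ & $m(m+1)/2$ & $m$, but $2m$ for $\SO_{2n}$ and\\
 & & highest weight $(c,\dots,c,\pm c)$\\ \hline
\end{tabular}
\end{center}
\medskip

The first column comes from adjoining a frame of $S$ to $V$, and the second from adjoining one vector. Rationality itself is known for $\SL_2$ \cite{Ka,BK}. For orthogonal groups there are also results on certain reducible representations. These include the spaces of all forms of an even degree \cite{GHP,Br}, and representations which contain $S$ \cite{HJ}.

Our results, Theorems \ref{tSp} and \ref{tO}, are collected in the next table. Here $\Har_k$ is the space of harmonic forms of degree $k$, and $\CC^j$ is a trivial representation.

\medskip
\begin{center}
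\begin{tabular}{|c|c|}\hline
Group & Generically free $V$ with $V/G$ rational\\ \hline\hline
$\Sp_{2n}$, $n\ge6$ & all\\ \hline
$\Sp_{10}$ & all, except possibly $\Lambda^5_0S\oplus\CC^j$, $j<10$\\ \hline
$\Sp_8$ & all $V\in\mathcal{C}$\\ \hline
$\Or_m$, $m\ge10^5$ & all\\ \hline
$\SO_m$, $m\ge10^5$ odd & all\\ \hline
$\SO_m$, $m\ge10^5$ even & all, except possibly $\Har_3\oplus\CC^j$, $j<m$\\ \hline
\end{tabular}
\end{center}
\medskip

So in types $B$, $C$, $D$ and in large rank the linear bound is replaced by the optimal one, and the restriction to $\mathcal{C}$ disappears, with one undecided family. Since $\Sp_{2n}$ is special, it also follows that for $n\ge6$ any two generically free representations of the same dimension are equivariantly birational.

One would like to have rationality for every generically free representation of every classical group, and we fall short of this. Besides the exceptions in the table, we leave open the symplectic groups of rank at most $3$ and the orthogonal groups with $m<10^5$. We have not optimized that constant. We do not improve the bounds of \cite{BBB} for $\SL_n$ and $G_2$. Our method needs quadratic covariants with a small target, and most representations of $\SL_n$ have none.

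The strategy is to construct a frame of $S$ from $v\in V$ instead of adjoining it. We take a quadratic covariant $\varphi$ which vanishes on a large subspace $L$, so that $\varphi$ is affine-linear on the cosets of $L$. This idea is Shepherd-Barron's method of covariants \cite{SB}, see also \cite{BB}. That method requires the restriction of $\varphi$ to a general coset to be surjective, which is hard to check for all highest weights at once. We avoid this check. Once $\varphi(v)$ is fixed and has central stabilizer, \emph{every} linear map from $V$ to a space of frames is the value of a covariant with parameter $\varphi(v)$. A general such map cuts out a section by linear equations as soon as $\dim L$ is large enough. For orthogonal groups $L$ must be stable under the diagonal sign changes; the reduction to this finite group is that of \cite{Bo}.

Section \ref{sLinear} contains the resulting criterion. Section \ref{sReduction} reduces the theorems to the class $\mathcal{C}$. Some small representations are treated in Section \ref{sGL} by letting the bilinear form vary. Sections \ref{sSp} and \ref{sO} deal with the symplectic and the orthogonal groups. One numerical estimate is deferred to Appendix \ref{aEstimate}.

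\section{Sections defined by linear equations}\label{sLinear}

From now on $G$ is $\Sp_m$, $\SO_m$ or $\Or_m$, its rank is $n$, and $Z=G\cap\{\pm1\}$. A \emph{covariant} is an equivariant polynomial map, and $\approx$ denotes birational equivalence. An irreducible $H$-stable subvariety $Y\subset X$ is a \emph{$(G,H)$-section} if $G\times^HY\to X$ is birational; then $X/G\approx Y/H$. We use the following known facts.

\begin{itemize}
\item[(F1)] \emph{No-name lemma} \cite{BK,PV}. An equivariant vector bundle or affine bundle $E$ over a generically free variety $X$ is generically trivial. In particular $E/G\approx X/G\times\Aff^{\mathrm{rk}\,E}$.

\item[(F2)] A variety with a torus action is birational to the product of its quotient with an affine space (Rosenlicht). Hence the birational type of $V/G$ depends only on its dimension and on the subgroup of $\GL(V)$ generated by $G$ and the scalings of the irreducible summands. We may therefore twist summands by $\det$, and for odd $m$ we may pass between $\Or_m$ and $\SO_m$. \emph{For odd $m$ we take $G=\SO_m$} unless stated otherwise.

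\item[(F3)] In a representation, the points with closed orbit and finite stabilizer form an open set. Near such a point all stabilizers are conjugate to subgroups of its stabilizer. If $G^\circ$ is semisimple, this open set is non-empty whenever the stabilizer in general position is finite (Luna, Popov; see \cite{PV}).

\item[(F4)] Let $D=\Lambda^2_0S$ in the symplectic case and $D=\Sym^2_0S$ in the orthogonal case. For $m\ge10$ the E-representations are $\CC$, $S$, $\fg$, $D$ and their twists by $\det$. The group $\PGL_m$ acts generically freely on the projective spaces of $\Sym^3S$ and $\Sigma^{2,1}S$ for $m\ge8$, and of $\Lambda^kS$ for $m\ge10$ and $3\le k\le m/2$. See \cite{PV,GL}, and for $\Or_{2n}$ also \cite[\S5 and Theorem A.1]{BBB}.

\item[(F5)] \cite[Theorems 2.3, 4.5, 5.12]{BBB}. If $\Sigma$ is an R-representation of $\SL_m$, then $(\Sigma\oplus S)/\SL_m$ is stably rational of level $m$. If $U$ is an R-representation of $\Sp_{2n}$, $n\ge4$, then $(U\oplus S)/\Sp_{2n}$ is rational. For $m\ge5$ the quotient $\Har_3/\SO_m$ is stably rational of level $m$.
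\end{itemize}

\begin{lemma}\label{lInterpolation}
Let $w$ be a point of a representation $W$ with closed orbit and stabilizer $\Gamma$. Let $U,R$ be representations of $G$. Every $\Gamma$-equivariant linear map $a\colon U\to R$ is the value at $w$ of a covariant $W\to\Hom(U,R)$.
\end{lemma}

\begin{proof}
Extend the morphism $gw\mapsto gag^{-1}$ from the closed orbit to $W$, and apply the Reynolds operator.
\end{proof}

\begin{lemma}\label{lTower}
Let $\Pi_1,\dots,\Pi_t$ be representations of a group $H$, each with an $H$-stable complete flag. Let $Y\subset\prod\Pi_i$ be irreducible and $H$-stable, with image $Y_i$ in $\Pi_1\times\dots\times\Pi_i$. Suppose that for each $i$ the generic fibre of $Y_i\to Y_{i-1}$ is dense in an affine subspace of $\Pi_i$. Then $Y/H$ is rational.
\end{lemma}

\begin{proof}
Adjoin triangular coordinates of $\Pi_1,\Pi_2,\dots$ one at a time. Each coordinate $x$ either lies in the field $K$ generated so far, or is transcendental over $K$. In the second case $H$ acts by substitutions $x\mapsto ax+b$ with $a,b\in K$. By Miyata's lemma (\cite{Mi}, \cite[Theorem 3.1]{AHK}), $K(x)^H$ is then purely transcendental over $K^H$.
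\end{proof}

For a homogeneous quadratic map $\varphi\colon U\to W$, let $\varrho(\varphi)$ be the least rank of a quadric $\xi\circ\varphi$ with $0\ne\xi\in W^\vee$. Suppose that $\varphi$ is a covariant and that $W$ is irreducible for $G^\circ$. Then the least rank is attained at a highest weight vector $\xi$, since this lies in the closure of every orbit in $\PP(W^\vee)$.

\begin{lemma}\label{lQuadrics}
Let $r=\dim W$ and $\varrho=\varrho(\varphi)$.
\begin{itemize}
\item[(a)] If $\varrho\ge r$, then $\varphi$ is dominant.
\item[(b)] If $\varrho>2r$, or more generally if the critical locus of $\varphi$ has codimension at least $r+2$, then $\varphi^{-1}(0)$ is irreducible and spans $U$.
\item[(c)] If $\varphi$ is a non-zero covariant between irreducible representations, then $\varrho\ge(\dim U)/r$.
\end{itemize}
\end{lemma}

\begin{proof}
The critical locus is the union of the radicals of the quadrics $\xi\circ\varphi$, so its codimension is at least $\varrho-r+1$. This gives (a). In (b) the scheme $\varphi^{-1}(0)$ is a complete intersection which is regular in codimension one, hence normal. It is a cone, hence irreducible. Its ideal is generated by quadrics, so it contains no linear form. For (c), choose $r$ translates of $\xi$ which form a basis of $W^\vee$. The common radical of their quadrics is a proper subrepresentation, so it is zero.
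\end{proof}

In the orthogonal case fix an orthonormal basis $e_1,\dots,e_m$. Let $A\subset\Or_m$ be the group of diagonal sign matrices, and put $H=A\cap G$. In the symplectic case let $H$ be a Borel subgroup. Put $d=\dim G/H$, which is $\binom m2$ or $n^2$ respectively, and put $M=S^{\oplus(m-1)}$.

\begin{lemma}\label{lFrames}
There are a dense open $G$-stable set $M^\circ\subset M$, an $H$-stable subspace $M_0\subset M$ of codimension $d$, and a $G$-map $M^\circ\to G/H$ whose fibre over the base point is $M^\circ\cap M_0$.
\end{lemma}

\begin{proof}
In the orthogonal case send $(s_j)$ to the non-degenerate flag it spans. Then $M_0$ is given by the conditions $s_j\in\langle e_1,\dots,e_j\rangle$.

In the symplectic case regard the $s_j$ as linear forms. Put $F_0=0$ and
\[
F_i=F_{i-1}^\perp\cap\ker s_1\cap\dots\cap\ker s_{m-2i+1}\qquad(1\le i\le n).
\]
For general $(s_j)$ this is a complete isotropic flag. It is the standard flag, spanned by $e_1,\dots,e_n$, if and only if $s_j(e_i)=0$ for $j\le m-2i+1$. These are $n^2$ linear equations.
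\end{proof}

The following is the criterion on which the paper rests.

\begin{proposition}\label{pCriterion}
Let $U$ be an R-representation. Suppose we are given a non-zero quadratic covariant $\varphi\colon U\to W$, a covariant $c\colon W\to\Hom(U,R)$ all of whose values have rank at most $p$, and an $H$-stable subspace $L\subset U$, such that
\begin{itemize}
\item[(i)] $\varphi$ vanishes on $L$;
\item[(ii)] for some $u\in U$, the point $(\varphi(u),\,c(\varphi(u))u)$ of $W\oplus R$ has a closed orbit and its stabilizer lies in $Z$;
\item[(iii)] $\dim L\ge\dim W+p+d$.
\end{itemize}
Then $\tilde U/G$ is rational.
\end{proposition}

\begin{proof}
Write $V=\tilde U$, and let $u$ be the $U$-component of $v\in V$. Put $\pi_1(v)=\varphi(u)$ and $\pi_2(v)=c(\varphi(u))u$. Let $X_0=V/L$, and let $X_1\subset X_0\times W$ and $X_2\subset X_0\times W\times R$ be the closures of the images of $V$.

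By (i), $\pi_1$ is affine-linear on the cosets of $L$. The map $\pi_2$ is affine-linear on the fibres of $V\to X_1$, because $\varphi(u)$ is constant there. So over dense open $H$-stable sets, the maps
\[
V\to X_2\to X_1\to X_0
\]
are affine bundles. By (iii), the first has rank at least $d$.

Put $\pi=(\pi_1,\pi_2)$, and if $V=U\oplus S$ include the $S$-component of $v$ in $\pi$ as well. Then $\pi$ is a covariant which is constant on the fibres of $V\to X_2$. Take a general $v_0\in V$. Its component $u_0$ is not in $L$. Let $L_0\subset L$ be the direction space of the fibre through $v_0$.

By (ii) and (F3), $\pi(v_0)$ has a closed orbit and stabilizer $\Gamma\subset Z$. If $V=U\oplus S$, then $\Gamma$ is trivial. If $V=U$, then $Z$ acts faithfully on $U$, hence by the same scalars as on $S$. In both cases every linear map $U\to M$ is $\Gamma$-equivariant. Since $u_0\notin L_0$ and $\dim L_0\ge d$, we can choose such a map $a_0$ with
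\[
a_0(u_0)\in M^\circ\cap M_0,\qquad a_0(L_0)+M_0=M.
\]
By Lemma \ref{lInterpolation} there is a covariant $a$ with $a(\pi(v_0))=a_0$. Put $\psi(v)=a(\pi(v))u$. This is a covariant $V\to M$, and it is affine-linear on the fibres of $V\to X_2$.

On the fibre through $v_0$, the map $\psi$ is onto $M/M_0$. So over a dense open $H$-stable subset of $X_2$, the equations $\psi(v)\in M_0$ define an affine subbundle $Y$, and $v_0\in Y$.

Now consider $F=\psi^{-1}(M^\circ\cap M_0)$. By Lemma \ref{lFrames} it is a fibre of a $G$-map $\psi^{-1}(M^\circ)\to G/H$, so $\psi^{-1}(M^\circ)=G\times^HF$. This variety is irreducible, so $H$ permutes the components of $F$ transitively. The set $Y\cap F$ is open in $F$, is $H$-stable, and contains $v_0$. Hence it is dense in $F$, and $Y$ is a $(G,H)$-section of $V$. Finally, Lemma \ref{lTower} applies to $Y\subset X_0\times W\times R\times V$.
\end{proof}

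\section{The reduction to irreducible representations}\label{sReduction}

\begin{lemma}\label{lReduction}
Let $m\ge8$, and let $V$ be generically free with an R-representation $U$ as a summand. Then $V/G\approx\tilde U/G\times\Aff^j$, where $j=\dim V-\dim\tilde U\ge0$.
\end{lemma}

\begin{proof}
If $U$ is generically free, this is (F1). Otherwise $-1\in G$ acts trivially on $U$, and it acts by $-1$ on some irreducible summand $U'$ of $V$. We have $\dim U'\ge m$. By (F3) and Lemma \ref{lInterpolation} there is a covariant $U\to\Hom(U',S)$ whose general value is surjective. It makes $U\oplus U'$ generically an affine bundle over $U\oplus S$. Apply (F1) twice.
\end{proof}

\begin{proposition}\label{pE}
Let $m\ge10$, and let $V$ be a generically free sum of E-representations. Then $V/G$ is rational.
\end{proposition}

\begin{proof}
By (F4) and (F2) we may assume that the summands are among $\CC$, $S$, $\fg$ and $D$. If $m$ is even, $S$ occurs, because $-1$ acts non-trivially.

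\emph{Case 1: $\fg$ occurs.} Write $V=\fg\oplus V'$. Then $V'$ contains $S$, or $m$ is odd and $V'$ contains $\fg$ or $D$. In this summand the weights $\pm\epsilon_i$ have multiplicity one. Let $V_0$ be the sum of their weight spaces, with coordinates $x_{\pm i}$.

Let $T$ be a maximal torus, with Lie algebra $\ft$ and normalizer $N(T)$. Then $\ft\oplus V'$ is a $(G,N(T))$-section, and $N(T)$ acts generically freely on $\ft\oplus V_0$. The $T$-invariants of $\ft\oplus V_0$ are generated by the coordinates of $\ft$ and the products $x_ix_{-i}$. The group $N(T)/T$ acts linearly on these, and acts on $\ft$ as a faithful reflection group. Chevalley's theorem and (F1) finish this case.

\emph{Case 2: $D$ occurs, $\fg$ does not, and $G$ is orthogonal.} Suppose first that $S$ occurs. For general $(\xi,s)\in D\oplus S$, orthogonalize $s,\xi s,\xi^2s,\dots$. This shows that the pairs with $\xi$ tridiagonal and $s\in\CC e_1$ form a linear $(G,H)$-section, on which $H$ acts faithfully. By Lemma \ref{lTower},
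\begin{equation}\label{eDS}
D\oplus S\ \text{is generically free and has a rational quotient.}
\end{equation}
Now use (F1). If $S$ does not occur, then $m$ is odd and $D$ occurs twice. The map $(\xi,\eta)\mapsto(\xi,[\xi,\eta])$ makes $D\oplus D$ generically an affine bundle over $D\oplus\fg$. The latter is generically free and falls under Case 1.

\emph{Case 3: $D$ occurs and $G$ is symplectic.} Write $V=D\oplus S\oplus V'$. The block-scalar elements $\mathfrak{a}\subset D$ form a section for $\SL_2^n\rtimes\mathfrak{S}_n$. Fixing a general vector of $S$ gives $V/G\approx(\mathfrak{a}\oplus V')/(\mathbb{G}_a^n\rtimes\mathfrak{S}_n)$. The group $\mathfrak{S}_n$ acts faithfully on $\mathfrak{a}$, and the field $K=\CC(\mathfrak{a})^{\mathfrak{S}_n}$ is rational. By Galois descent, $\CC(V)^G$ is the field of invariants of a linear representation of a unipotent group over $K$. It is rational over $K$ by Miyata's lemma.

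\emph{Case 4: only $S$ and $\CC$ occur.} Then $S$ occurs at least $m-1$ times, so $V=M\oplus V'$. The subspace $M_0\oplus V'$ is a $(G,H)$-section, and Lemma \ref{lTower} applies.
\end{proof}

\section{Representations coming from the general linear group}\label{sGL}

For a partition $\lambda$ of $k$, let $\Sigma^\lambda_0S\subset\Sigma^\lambda S\subset S^{\otimes k}$ be the space of harmonic tensors of type $\lambda$.

\begin{proposition}\label{pGL}
Let $U=\Sigma^\lambda_0S$. Then $\tilde U/G$ is rational in the following cases:
\begin{itemize}
\item[(1)] $G=\Sp_m$, $m\ge8$, $k=3$, and $U\neq\Lambda^3_0\CC^8$;
\item[(2)] $G$ is orthogonal but not $\SO_{2n}$, $m\ge17$, and $\lambda=(3)$;
\item[(3)] $G$ is orthogonal, $m\ge17$, and $\lambda=(1^k)$ with $3\le k\le8$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\Sigma=\Sigma^\lambda S$. For odd $m$ we use (F2) to replace $G$ by $\Or_m$, and we twist $U$ and $\Sigma$ by $\det$ if $k$ is even. Then $-1$ acts on $U$ as $-1$. Let $e$ be the weight of the scalars on $\Sigma$. By (F4), the stabilizer in general position of $\Sigma$ in $\GL_m$ is $\mu_e$.

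\emph{Step 1: varying the form.} Let $B$ be the space of bilinear forms on $S$ with the same symmetry as the form defining $G$. Let $E$ be the variety of pairs $(t,Q)\in\Sigma\times B$ with $Q$ non-degenerate and $t$ harmonic for $Q$. For $G=\Sp_m$ or $\Or_m$ we have $E=\GL_m\times^GU$, so $U/G\approx E/\GL_m$. For $G=\SO_m$ one has to adjoin a square root $\tau$ of $\det Q$.

We claim that $E$ is birational to a vector bundle over $\Sigma$ of rank at least $\binom m2-m\ge2m+1$. In case (3), and for $\Sym^3S$ in case (1), every tensor is harmonic and the claim is clear. Otherwise harmonicity is the vanishing of one contraction $\gamma\colon\Sigma\times B\to S$, which gives $m$ linear conditions on $Q$. It remains to see that $E\to\Sigma$ is dominant. Its differential is onto at $(t,Q)$ if $\gamma(t,\cdot)$ is onto.

So consider the condition $x\circ\gamma(t,\cdot)=0$ on $t\in U$, for a fixed linear form $x\ne0$. Suppose $x=\langle z^\vee,\cdot\rangle$, where $z,z^\vee$ is a hyperbolic pair. Take for $t$ the projection to $\Sigma$ of $z\otimes\beta$, where $\beta\in B^\vee$ is a harmonic $2$-tensor on $\{z,z^\vee\}^\perp$. Then $x\circ\gamma(t,\cdot)$ is a non-zero multiple of $\beta$. Hence the condition has codimension at least $\binom{m-2}2-1\ge m$. By semicontinuity the same holds for non-isotropic $x$. As $x$ varies in $\PP^{m-1}$, a general $t\in U$ satisfies the condition for no $x$. This proves the claim.

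\emph{Step 2: a level.} By (F5) and (F2), $(\Sigma\oplus S)/\GL_m$ is stably rational of level $m+1$. Let $X$ be a generically free equivariant vector bundle of rank $j$ over an open subset of $\Sigma$. By (F1), $X/\GL_m\times\Aff^m\approx(\Sigma\oplus S)/\GL_m\times\Aff^j$. Hence
\begin{equation}\label{eLevel}
X/\GL_m\times\Aff^i\ \text{is rational if } i\ge m \text{ and } i+j\ge2m+1 .
\end{equation}

\emph{Step 3: $e$ even.} This happens only in case (3) with $m$ and $k$ even, and then $\tilde U=U\oplus S$. Take $X=\Sigma\oplus S$. By (F1), the generic fibre of $\tilde U/G$ over $X/\GL_m$ is the space of all symmetric matrices $Q$, or for $\SO_m$ the hypersurface $\det Q=\tau^2$. The latter is rational, because $\det Q$ has degree one in the last diagonal entry. Now apply \eqref{eLevel}.

\emph{Step 4: $e$ odd.} We argue as in the Severi--Brauer method of \cite{BBB10,BBB}. The algebra $\mathrm{End}(S)$ descends to a central simple algebra $\mathcal{A}$ of degree $m$ over $\CC(\Sigma)^{\GL_m}$, whose period divides $e$. Its index $\iota$ is therefore an odd divisor of $m$. An equivariant vector bundle on which $\mu_e$ acts through one character is generically a module over a tensor power of $\mathcal{A}$. So it is a direct sum of subbundles whose ranks divide $\iota$.

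If $G=\Sp_m$ or $\Or_m$, let $X$ be a non-zero quotient bundle of $E$ of rank at most $m$. The group $\mu_e$ acts on it by $\zeta^{-2}$, so $X$ is generically free. Then (F1) and \eqref{eLevel} show that $E/\GL_m$ is rational.

If $G=\SO_{2n}$, we are in case (3), and $\iota\le m/2$. Choose an equivariant subbundle $S_1\subset\Sigma\times S$ of rank $\iota$, and let $X=\Sym^2S_1^\vee$. This is again generically free. The generic fibre of $U/G$ over $X/\GL_m$ consists of the pairs $(Q,\tau)$ with $Q|_{S_1}$ prescribed and $\det Q=\tau^2$. As in Step 3 it is rational. Its dimension is $\binom{m+1}2-\binom{\iota+1}2\ge2m+1$, so \eqref{eLevel} applies.
\end{proof}

\begin{proposition}\label{pLambda3}
The quotient $\Lambda^3_0\CC^8/\Sp_8$ is rational.
\end{proposition}

\begin{proof}
Step 1 above still applies. The group $\GL_8$ has a dense orbit in $\Lambda^3\CC^8$, that of the invariant $3$-form of $\mathfrak{sl}_3$. Its stabilizer is $\mu_3\times\Gamma$, where $\Gamma=\mathrm{Aut}(\mathfrak{sl}_3)=\PGL_3\rtimes\ZZ/2$; see \cite{GL}. The fibre of $E$ over this form is dense in
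\[
F=\ker(\Lambda^2\mathfrak{sl}_3\to\mathfrak{sl}_3)=\Sym^3\CC^3\oplus(\Sym^3\CC^3)^\vee ,
\]
and the outer automorphisms exchange the two summands. By (F2) it suffices to show that $F/\Gamma$ is rational.

Define $\varphi\colon F\to\mathfrak{sl}_3^\vee\cong\mathfrak{sl}_3$ by $\varphi(f,g)(\xi)=\langle\xi f,g\rangle$. It is equivariant up to a sign. The quadric of $\xi$ has twice the rank of $\xi$ on $\Sym^3\CC^3$, hence rank at least $12$. So $\varphi$ is dominant. A general combination of the six off-diagonal components has rank $18$. Hence the critical locus of these six components has dimension at most $\max(4+8,\,5+2)=12$. By Lemma \ref{lQuadrics}(b) their zero locus $Y$ is irreducible. It is therefore a $(\Gamma,N)$-section, where $N=T\rtimes(\mathfrak{S}_3\times\ZZ/2)$ is the normalizer of the diagonal torus $T\subset\PGL_3$.

Write $F=F_1\oplus F_2\oplus F_3$ according to the types $x_i^3$, $x_i^2x_j$, $x_1x_2x_3$ of the monomials. Let $a_i,b_{ij}$ be the coefficients of $x_i^3,x_i^2x_j$ in $f$, and let $a'_i,b'_{ij}$ be those in $g$. The equations of $Y$ have the form
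\[
a_jb'_{ji}+a'_ib_{ij}=\text{a function on }F_2\oplus F_3\qquad(i\neq j).
\]
This is a square linear system in $a,a'$. Its determinant is a non-zero binomial in $b,b'$. So $Y$ is $N$-equivariantly birational to $F_2\oplus F_3$.

The group $\mathfrak{S}_3\times\ZZ/2$ permutes the twelve monomial lines of $F_2$ simply transitively, and their weights are the six roots. So $F_2$ has a summand $F'$ with coordinates $u_\alpha$, one for each root, which are permuted by this group. The $T$-invariants of $F'$ are generated by the three products $p_i=u_\alpha u_{-\alpha}$ and by two cubic monomials $q,q'$ with $qq'=p_1p_2p_3$. Hence $N$ acts generically freely on $F'$, and $\CC(F')^N$ is generated by $q+q'$ and the elementary symmetric functions of the $p_i$. We conclude by (F1).
\end{proof}

\section{The case of the symplectic group}\label{sSp}

\begin{theorem}\label{tSp}
Let $V$ be a generically free representation of $G=\Sp_{2n}$. Suppose that $n\ge5$, or that $n=4$ and some summand of $V$ is an R-representation. Then $V/G$ is rational, except possibly if $n=5$ and $V=\Lambda^5_0S\oplus\CC^j$ with $j<10$.
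\end{theorem}

The main case is the following.

\begin{proposition}\label{pSp}
Let $n\ge4$, and let $U=\Sigma^\lambda_0S$ with $|\lambda|\ge5$ odd. Suppose $U\ne\Lambda^5_0\CC^{10}$. Then $U/G$ is rational.
\end{proposition}

\begin{proof}
The representation $U$ is a generically free R-representation \cite{PV}, and it carries an invariant symplectic form. Let $\varphi\colon U\to\fg^\vee\cong\fg$ be the moment map, $\varphi(u)(\xi)=\langle\xi u,u\rangle$.

For a weight $\chi=(\chi_1,\dots,\chi_n)$ put $h(\chi)=\sum\chi_i$. Let $L$ be the sum of the weight spaces $U_\chi$ for which either $h(\chi)\ge3$, or $h(\chi)=1$ and the last non-zero entry of $\chi$ is negative. This set of weights is stable under adding positive roots, so $L$ is $H$-stable. A sum of two such weights has $h\ge4$, or has $h=2$ and a negative entry. It is therefore neither a root nor zero, and $\varphi$ vanishes on $L$.

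We shall show below that
\begin{equation}\label{eSp}
\dim L\ge3n^2+3n,\qquad\varrho(\varphi)>4n^2 .
\end{equation}
Assume this. By Lemma \ref{lQuadrics}, $\varphi$ is dominant. By the same lemma, the zero locus $\varphi^{-1}(\ft)$ of its $2n^2$ root components is irreducible and spans $U$. So there is $u$ such that $\xi=\varphi(u)$ is a regular element of $\ft$, and $u$ has a non-zero component in each $U_{\pm\epsilon_i}$.

Choose a $T$-equivariant linear map $b\colon U\to S$ such that no coordinate of $b(u)$ vanishes. Then $(\xi,b(u))$ has a closed orbit and trivial stabilizer. By Lemma \ref{lInterpolation}, $b=c(\xi)$ for a covariant $c\colon\fg\to\Hom(U,S)$. Proposition \ref{pCriterion} now applies with $p=2n$, because $\dim\fg+2n+d=3n^2+3n$.

It remains to prove \eqref{eSp}. The number $\varrho(\varphi)$ is the rank on $U$ of a root vector for $2\epsilon_1$. By the representation theory of $\mathfrak{sl}_2$, the image of this root vector contains every $U_\chi$ with $\chi_1\ge1$. We count weights in some Weyl group orbits.

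\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
Orbit of & weights of the kind defining $L$ & weights with $\chi_1\ge1$\\ \hline\hline
$(1,1,1)$ & $2\binom n3$ & $4\binom{n-1}2$\\ \hline
$(2,1)$ & $3\binom n2$ & $4(n-1)$\\ \hline
$(1^5)$ & $10\binom n5$ & $16\binom{n-1}4$\\ \hline
$(2,1,1,1)$ & $23\binom n4$ & $32\binom{n-1}3$\\ \hline
$(2,2,1)$ & $8\binom n3$ & $12\binom{n-1}2$\\ \hline
\end{tabular}
\end{center}
\medskip

An orbit occurs in $U$ if its dominant weight is at most $\lambda$ in the dominance order.

For $n\ge7$ the orbit of $(1^5)$ occurs, and it alone gives \eqref{eSp}.

For $n=5,6$ and $\lambda_1\ge2$ the orbit of $(2,1,1,1)$ occurs. It gives $115\ge90$ and $128>100$ for $n=5$, and $345\ge126$ and $320>144$ for $n=6$.

For $n=6$ and $\lambda=(1^5)$ the weight $(1,1,1)$ has multiplicity $2$. We get $60+80\ge126$ and $80+80>144$.

For $n=4$ and $\lambda\ne(2,1,1,1)$ all the orbits in the table except $(1^5)$ occur. We get $81\ge60$ and $92>64$.

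For $n=4$ and $\lambda=(2,1,1,1)$, the decomposition $\Lambda^4_0S\otimes S=U\oplus\Lambda^3_0S$ shows that $(1,1,1)$ has multiplicity $4$. We get $32+18+23\ge60$ and $48+12+32>64$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tSp}]
By Proposition \ref{pE} we may assume that $V$ has an R-representation $U=\Sigma^\lambda_0S$ as a summand. By Lemma \ref{lReduction} it is enough to treat $\tilde U$. If $|\lambda|$ is even, $\tilde U/G$ is rational by (F5). If $|\lambda|$ is odd, use Propositions \ref{pGL}, \ref{pLambda3} and \ref{pSp}. This leaves $V=\Lambda^5_0\CC^{10}\oplus V'$. If $\dim V'\ge10$, then $V/G$ is rational by (F1) and (F5). Otherwise $V'$ is trivial.
\end{proof}

\section{The case of orthogonal groups}\label{sO}

\begin{theorem}\label{tO}
Let $m\ge10^5$, and let $V$ be a generically free representation of $G=\Or_m$ or $\SO_m$. Then $V/G$ is rational, except possibly if $G=\SO_m$, $m$ is even, and $V=\Har_3\oplus\CC^j$ with $j<m$.
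\end{theorem}

Throughout this section $m\ge10^5$ and $U$ is an R-representation. We let $\lambda$ be a highest weight of $U$ for $\SO_m$, and put $k=\sum|\lambda_i|$, so $k\ge3$. The characters of $A$ are the products $\chi_I$ of the diagonal entries indexed by subsets $I\subset\{1,\dots,m\}$. We begin with the large representations.

\begin{lemma}\label{lLarge}
Let $\varphi\colon U\to W$ be a non-zero quadratic covariant to an R-representation $W$ of dimension $r\ge2d$. If
\begin{equation}\label{eLarge}
\dim U\ge2r^2+2^m\dim W^H,
\end{equation}
then $\tilde U/G$ is rational.
\end{lemma}

\begin{proof}
By Lemma \ref{lQuadrics}(c) and (a), $\varphi$ is dominant. So by (F3), condition (ii) of Proposition \ref{pCriterion} holds with $c=0$.

Let $L$ be a maximal $H$-stable subspace on which $\varphi$ vanishes. Its orthogonal $L^\perp$ with respect to all components of $\varphi$ has codimension at most $r\dim L$. Let $C$ be an $H$-stable complement of $L$ in $L^\perp$. On each isotypic component of $C$ the map $\varphi$ takes values in $W^H$. By maximality of $L$ it has no non-trivial zero there, so the component has dimension at most $\dim W^H$. Hence
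\[
(r+1)\dim L\ge\dim U-2^m\dim W^H\ge2r^2\ge(r+1)(r+d).
\]
This is condition (iii).
\end{proof}

\begin{proposition}\label{pLarge}
If $k\ge9$ and $\lambda_2\ne0$, then $\tilde U/G$ is rational.
\end{proposition}

\begin{proof}
Suppose first that $U$ has an invariant symmetric form. Let $x_{ab}$ be the standard generators of $\mathfrak{so}_m$. The elements
\[
P_{abcd}=x_{ab}x_{cd}-x_{ac}x_{bd}+x_{ad}x_{bc}
\]
span a copy of $\Lambda^4S$ in the enveloping algebra, and they act on $U$ by self-adjoint operators. Each is proportional to the difference of the Casimir elements of the two factors of a subalgebra $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. On an $\mathfrak{so}_4$-module of highest weight $(\lambda_1,\lambda_2)$ this difference is a non-zero multiple of $\lambda_2(\lambda_1+1)$. So the quadrics $\langle P_{abcd}u,u\rangle$ define a non-zero covariant $U\to W=\Lambda^4S$.

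Here $W^H=0$. One of $(1^9)$ and $(1^{10})$ is a weight of $U$. Counting its Weyl group orbit gives
\[
\dim U\ge2^9\binom n9\ge\frac{(m-17)^9}{9!}\ge\frac{m^8}{288}\ge2\binom m4^2 ,
\]
and Lemma \ref{lLarge} applies.

The only other possibility is that $G=\SO_{2n}$, $n$ is odd and $\lambda_n\neq0$. After an outer automorphism, $\lambda_n=c>0$. Then $\lambda=\lambda'+2c\,\omega_n$, where $\omega_n$ is the highest weight of a half-spin representation $\Delta$, and $V_{\lambda'}$ has an invariant symmetric form.

The Cartan product makes $\bigoplus_{\mu,\nu}V_\mu\otimes V_\nu$ an integral domain, and exchanging the factors is an automorphism of it. We have $\Delta\otimes\Delta=\Lambda^n_+\oplus\Lambda^{n-2}\oplus\dots\oplus\Lambda^1$, and the summands are alternately symmetric and skew. So $\Lambda^1$ and $\Lambda^5$ have the same symmetry. Multiply $2c-1$ copies of the highest weight vector of $\Lambda^1$, the highest weight vector of $\Lambda^5$, and the invariant in $\Sym^2V_{\lambda'}$. The product is a non-zero highest weight vector in $\Sym^2U$. This gives a non-zero quadratic covariant from $U$ to
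\[
W=\Sigma^{2c,1,1,1,1}_0S\subset\Sym^{2c-1}S\otimes\Lambda^5S .
\]
The inequality \eqref{eLarge} is verified in Appendix \ref{aEstimate}.
\end{proof}

In the remaining cases we may assume, by (F2), that $U=\Sigma^\lambda_0S\subset S^{\otimes k}$. Let the elementary matrices $E_{ab}$ act on $S^{\otimes k}$ as derivations. Let $\varphi\colon U\to D$ be the traceless part of the symmetric matrix
\[
\varphi_{ab}(u)=\langle E_{ab}u,u\rangle .
\]
Let $f$ be the dimension of the Specht module of $\lambda$. A highest weight vector of $D$ maps $z^\vee$ to $z$ and kills $z^\perp$, where $z,z^\vee$ is a hyperbolic pair. Its quadric is non-degenerate on the space of tensors in $\Sigma^\lambda S$ which are linear in $z^\vee$ and harmonic of degree $k-1$ in $\{z,z^\vee\}^\perp$. Hence
\begin{equation}\label{eRank}
\varrho(\varphi)\ge f\binom{m-2}{k-1},\qquad\text{and}\quad\varrho(\varphi)\ge\dim\Har_{k-1}(\CC^{m-2})\ \text{ if }\lambda=(k).
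\end{equation}

Let $Y\subset U$ be the locus where $\varphi$ is diagonal, and let $N\subset\Or_m$ be the group of signed permutation matrices. If $4\le k\le8$, or if $\lambda=(k)$ with $k\ge4$, then $\varrho(\varphi)>m^2$. By Lemma \ref{lQuadrics}, in these cases
\begin{equation}\label{eY}
\varphi\ \text{is dominant, and}\ Y\ \text{is irreducible and spans}\ U.
\end{equation}

\begin{lemma}\label{lSmall}
Let $b$ be an $N$-equivariant projection of $U$ onto a subspace $R_0$, and let $0<j<m$. Suppose that for some $u\in Y$ the matrix $\varphi(u)$ has distinct eigenvalues, and $b(u)$ has a non-zero $\chi_I$-component for every $I$ with $|I|=j$. Suppose also that $\varphi$ vanishes on an $A$-stable subspace $L$ with $\dim L\ge m^2+\dim R_0$. Then $\tilde U/G$ is rational.
\end{lemma}

\begin{proof}
The matrices in $D$ with distinct eigenvalues are the $g\xi g^{-1}$ with $\xi$ diagonal, and $g\in\Or_m$ is determined up to $N$. So $g\xi g^{-1}\mapsto gbg^{-1}$ is a morphism on this open set. Multiplying it by a power of the discriminant gives a covariant $c\colon D\to\mathrm{End}(U)$ of rank at most $\dim R_0$.

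The point $\varphi(u)$ has a closed orbit, and its stabilizer in $\Or_m$ is $A$. An element of $A$ which fixes $b(u)$ is killed by all $\chi_I$ with $|I|=j$, so it is $\pm1$. Since $\dim D+d\le m^2$, Proposition \ref{pCriterion} applies.
\end{proof}

\begin{proposition}\label{pMixed}
If $k\le8$ and $\lambda$ is neither a row nor a column, then $\tilde U/G$ is rational.
\end{proposition}

\begin{proof}
For $|I|=k$, the $\chi_I$-component of $U$ consists of the tensors in $\Sigma^\lambda S$ which are multilinear in the $e_a$, $a\in I$. It has dimension $f\ge2$. Let $U'$ be the sum of these components, let $R_0$ be the sum of all the others, and let $b$ be the projection onto $R_0$.

Every weight space of $\Sigma^\lambda S$ for $\GL_m$ has dimension at most $f$. The weights which contribute to $R_0$ are monomials divisible by a square. So
\[
\dim R_0\le fm\binom{m+k-3}{k-2}.
\]
The characters $\chi_I$ with $|I|=k-2$ occur in $R_0$. Indeed, $x_{ab}$ kills a multilinear tensor involving $e_a$ and $e_b$ only if that tensor is skew in $e_a,e_b$, and $\lambda$ is not a column.

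For $k\ge4$, the vector $u$ required in Lemma \ref{lSmall}, with $j=k-2$, exists by \eqref{eY}. Now let $\lambda=(2,1)$. By \eqref{eRank}, $\varrho(\varphi)\ge(m-2)(m-3)$. So $\varphi$ is dominant, and the $m-1$ quadrics $\varphi_{1a}$, $a\neq1$, have an irreducible zero locus. Let $\hat U$ be the variety of pairs $(u,\ell)$ such that $\varphi(u)$ has distinct eigenvalues and $\ell$ is an eigenline. It follows that $\hat U$ is irreducible.

Write $u$ in an orthonormal eigenbasis of $\varphi(u)$ whose first vector lies in $\ell$. The vanishing of the $\chi_{\{1\}}$-component of $u$ is a closed condition on $\hat U$. If it held identically, a component of $Y$ would lie in $U'$. This is impossible, since $U'$ has codimension $m(m-2)>\binom m2$. So for general $u$ the condition fails for all $m$ eigenlines. A translate of $u$ is then as required, with $j=1$.

To construct $L$, choose an isotropic subspace $J$ of dimension $\lfloor f/2\rfloor\ge f/3$ in the multilinear part of $\Sigma^\lambda\CC^k$. Choose disjoint sets $B_1,\dots,B_k$ of $\lfloor m/k\rfloor$ indices each. For $\mathbf{a}\in\prod B_i$, let $J_{\mathbf{a}}\subset U$ be the image of $J$ under the map which sends the $i$-th basis vector of $\CC^k$ to $e_{a_i}$. Put $L=\bigoplus J_{\mathbf{a}}$, which is $A$-stable.

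An operator $E_{ab}$ can pair $J_{\mathbf{a}}$ non-trivially with $J_{\mathbf{a}'}$ only by replacing an index with one from the same set $B_i$. In that case the pairing is the given form on $J$, which is zero. So $\varphi$ vanishes on $L$. Finally, $3k^k/(k-2)!<7\cdot10^4$ for $3\le k\le8$, and for $m\ge10^5$ we obtain
\[
\dim L\ge\frac f3\Big\lfloor\frac mk\Big\rfloor^k\ge m^2+fm\binom{m+k-3}{k-2}.\qedhere
\]
\end{proof}

For $U=\Har_k$ we use the apolar product of polynomials, so that $\varphi_{ab}(u)=\langle\partial_au,\partial_bu\rangle$.

\begin{proposition}\label{pRow}
If $U=\Har_k$ with $k\ge5$, then $\tilde U/G$ is rational.
\end{proposition}

\begin{proof}
Let $R_0$ be the span of the polynomials $(x_a+ix_b)^k-(x_a-ix_b)^k$, $a\neq b$. It is $N$-stable and has dimension at most $m^2$. It contains all $\chi_I$ with $|I|=1$ if $k$ is odd, and all $\chi_I$ with $|I|=2$ if $k$ is even. For any $N$-equivariant projection onto $R_0$, the vector $u$ of Lemma \ref{lSmall} exists by \eqref{eY}.

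Divide the variables into three sets $B_0,B_1,B_2$, each of size at least $\lfloor m/3\rfloor$. For $i=1,2$ let $J_i$ be a maximal isotropic subspace of the space of harmonic quadrics $\sum_{a\in B_i}y_ax_a^2$. Let $L$ be spanned by the products $gq_1q_2$, where $q_i\in J_i$ and $g$ is harmonic of degree $k-4$ in the variables $B_0$. This is an $A$-stable subspace of $U$.

Consider $\langle\partial_a(gq_1q_2),\partial_b(g'q_1'q_2')\rangle$. If $a$ and $b$ lie in different sets, it vanishes for reasons of degree. Otherwise it has a factor $\langle q_1,q_1'\rangle$ or $\langle q_2,q_2'\rangle$, which is zero. So $\varphi$ vanishes on $L$. Moreover $\dim L\ge\lfloor m/3\rfloor(\lfloor m/6\rfloor-1)^2\ge2m^2$.
\end{proof}

\begin{proposition}\label{pQuartic}
If $U=\Har_4$, then $\tilde U/G$ is rational.
\end{proposition}

\begin{proof}
Put $N_G=N\cap G$. By \eqref{eY}, $Y$ is a $(G,N_G)$-section of $U$. Write $U=U_0\oplus U_2\oplus U_4$ according to the size of $I$. The space $U_0$ consists of the forms
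\[
l=\sum_{a<b}y_{ab}(6x_a^2x_b^2-x_a^4-x_b^4),
\]
and $\varphi_{ab}(l)=0$ for $a\ne b$. So for $u\in U_2\oplus U_4$, the condition $u+l\in Y$ is a square linear system in the $y_{ab}$. We show that it is invertible for one $u$, namely
\[
u=\sum_{a<b}x_ax_b\Big(x_a^2+x_b^2-\frac6{m-2}\sum_{c\ne a,b}x_c^2\Big).
\]
Put $y_{ba}=y_{ab}$ and $y_a=\sum_{c\neq a}y_{ac}$. Using $\langle x^\alpha,x^\alpha\rangle=\alpha!$ one finds
\[
\langle\partial_au,\partial_bl\rangle+\langle\partial_bu,\partial_al\rangle=\frac{24}{m-2}\big(6m\,y_{ab}-(m+4)(y_a+y_b)\big).
\]
The map $(y_{ab})\mapsto(y_a+y_b)$ has eigenvalues $2m-2$, $m-2$ and $0$. None of these equals $6m/(m+4)$. Hence $Y$ is equivariantly birational to $U_2\oplus U_4$.

Let $F=U_2$ for odd $m$, and $F=U_2\oplus S$ for even $m$. This is a faithful representation of $N_G$, so
\[
\tilde U/G\approx F/N_G\times\Aff^{\binom m4}.
\]
The diagonal matrices in $D$, together with $S$, form a faithful representation of $N_G$ of dimension $2m-1$. Its quotient is $(D\oplus S)/G$, which is rational by \eqref{eDS}. By (F1), $F/N_G$ is stably rational of level $2m-1\le\binom m4$.
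\end{proof}

\begin{proof}[Proof of Theorem \ref{tO}]
By Proposition \ref{pE} and Lemma \ref{lReduction} it is enough to treat $\tilde U$ for an R-representation $U$. If $\lambda$ has at least two rows, use Proposition \ref{pLarge} for $k\ge9$, and Propositions \ref{pGL}(3) and \ref{pMixed} for $k\le8$. If $\lambda$ is a row, use Propositions \ref{pRow}, \ref{pQuartic} and \ref{pGL}(2). This leaves $G=\SO_{2n}$ and $V=\Har_3\oplus V'$. If $\dim V'\ge m$, then $V/G$ is rational by (F1) and (F5). Otherwise $V'$ is trivial.
\end{proof}

\appendix
\section{An estimate for $\SO_{2n}$}\label{aEstimate}

Let $m=2n\ge10^5$, $\lambda_n=c>0$, $W=\Sigma^{2c,1,1,1,1}_0S$ and $r=\dim W$. We verify \eqref{eLarge}.

Suppose $c=1$. Then $W\subset S\otimes\Lambda^5S$ involves only characters $\chi_I$ with $|I|=4$ or $6$. So $W^H=0$ and $r\le m^6$. The Weyl group orbit of $\lambda$ gives $\dim U\ge2^{n-1}\ge2m^{12}$, as required.

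Suppose $c\ge2$, and put $t=1+2c/(n-1)$. The function $s\mapsto\log(1+2c/s)$ is convex, and the mean of $a+b$ over $0\le a<b<n$ is $n-1$. So Weyl's dimension formula gives
\[
\dim U\ge\dim V_{(c,\dots,c)}=\prod_{0\le a<b<n}\Big(1+\frac{2c}{a+b}\Big)\ge t^{n(n-1)/2}.
\]
The number $1+2c/s$ is at most $t^{(n-1)/s}$ for $s<n$, by Bernoulli's inequality, and at most $t$ for $s\ge n$. Hence
\[
r\le m^5\prod_{s=1}^{m-1}\Big(1+\frac{2c}s\Big)\le m^5\,t^{\,n(2+\log n)} .
\]
Since $\log t\ge4/(n+3)$, the logarithm to the base $t$ of $2^{m+1}r^2$ is at most
\[
\frac{n+3}4\big((2n+1)\log2+10\log(2n)\big)+2n(2+\log n).
\]
For $n\ge5\cdot10^4$ this is at most $0.36\,n^2<n(n-1)/2$. Thus $\dim U\ge2^{m+1}r^2$, which implies \eqref{eLarge}.

\end{document}
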